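# Decoding binary codes at the Gilbert–Varshamov bound in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every rate, we construct binary codes that approach the Gilbert–Varshamov bound and can be decoded in polynomial time from worst-case errors up to half their designed distance. This was previously known only for rates up to about 0.02. The codes are nonlinear, and the construction and encoder are randomized. We also obtain:

- explicit binary codes that are list decodable beyond the Blokh–Zyablov radius at rates above about 0.2;
- binary codes that achieve list-decoding capacity with subexponential-time decoding;
- efficiently decodable lattices that approach the Minkowski–Hlawka bound.

The main tool is a soft-decision decoder for algebraic codes whose success condition is a log-likelihood bound.

## 1. Introduction

Write h for the binary entropy function. Random binary linear codes of rate 1−h(δ)−ε have relative distance at least δ. This is the Gilbert–Varshamov (GV) bound. They are also list decodable to radius δ, which is list-decoding capacity. Gallager proved the first property for LDPC codes. Mosheiff, Resch, Ron-Zewi, Silas and Wootters [MRRSW] proved the second, motivated by the search for fast decoders for optimal codes.

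Over large alphabets, efficient list decoding up to capacity is known [GR08, ST, BCPZZ]. Over the binary alphabet, efficient decoding has been open even at radius δ/2. To our knowledge, the best previous results are the following.

**Unique decoding.** Thommesen [Th] showed that random concatenated codes meet the GV bound. Guruswami and Indyk [GI] decoded such codes up to half the distance in polynomial time for rates up to about 10⁻⁴. Folded Reed–Solomon codes extend this to about 0.02 [Ru]. Recent work on concatenation and the GV bound [DMW, A] also concerns low rates.

**List decoding.** The general benchmark for polynomial time is due to Guruswami and Rudra [GR09]. They reach radius ρ at the Blokh–Zyablov rate

$$1-h(\rho)-\rho\int_0^{1-h(\rho)}\frac{dx}{h^{-1}(1-x)}.$$

Constructions from algebraic-geometry codes improve on this at high rates, without reaching the GV bound [TV]. We know of no binary codes that achieve list-decoding capacity with decoding time 2^{o(N)}, where N is the length.

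**Lattices.** Efficiently decodable lattices were known within a factor O(√(log N)) of Minkowski's bound [MP], and later within (log N)^ε [KM].

### Results

Polynomial running times have exponents that depend on the fixed parameters. In Theorems 1–3, fix 0<δ<1/2 and 0<ε<1−h(δ).

**Theorem 1 (unique decoding at the GV bound).** For infinitely many N, a randomized polynomial-time construction outputs a polynomial-time randomized encoder Enc and a deterministic polynomial-time decoder Dec, for a set of at least 2^{(1−h(δ)−ε)N} messages. With probability 1−2^{−Ω(N)} over the construction, there is a code C⊂{0,1}^N such that:

1. C has minimum distance greater than δN.
2. For every message m, we have Enc(m,ω)∈C for all but a 2^{−Ω(N)} fraction of the coin strings ω.
3. If Enc(m,ω)∈C, then Dec(y)=m for every y within distance δN/2 of Enc(m,ω).

In particular, C has rate at least 1−h(δ)−ε. The errors may depend on the code, the message and the encoder's coins. The decoder does not know the coins.

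**Theorem 2 (explicit list decoding).** For infinitely many N, there is a binary code of length N and rate at least 1−h(δ)−ε that is list decodable from δN/2 errors with constant list size. Construction, encoding and decoding take deterministic polynomial time.

Numerically, this exceeds the Blokh–Zyablov radius for rates above about 0.2:

| Rate | 0.25 | 0.5 | 0.75 | 0.9 |
|---|---|---|---|---|
| Blokh–Zyablov radius | 0.101 | 0.041 | 0.012 | 0.0030 |
| Theorems 1 and 2 | 0.107 | 0.055 | 0.021 | 0.0065 |

**Theorem 3 (capacity in subexponential time).** For infinitely many N, there is an explicit binary code of length N and rate at least 1−h(δ)−ε that is list decodable from δN errors in deterministic time exp(N^{1−ε/5}). With probability 1−2^{−Ω(N)}, a suitable random subcode has the same guarantees and list size at most 4/ε. Both codes have polynomial-time encoders.

The explicit code is a Reed–Solomon code over a prime field, with its symbols written in binary.

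**Theorem 4 (lattices).** Fix ε>0. For infinitely many N, a randomized polynomial-time algorithm outputs a full-rank lattice Λ⊂ℚ^N and a number

$$D\ge(1-\varepsilon)\sqrt{N/(2\pi e)}\,(\det\Lambda)^{1/N}.$$

With probability 1−2^{−Ω(N)}, every nonzero vector of Λ is longer than D, and a deterministic polynomial-time decoder recovers each x∈Λ from any rational y with ‖x−y‖≤D/2.

Theorems 1, 2 and 4 follow from one result about codes over a constant-size field. A *weight system* is a family of functions ν_i: F_q→[0,1], for 1≤i≤n, with Σ_a ν_i(a)≤1. The *cost* of c∈F_q^n is

$$\operatorname{cost}(c)=\sum_{i=1}^n\ln\frac1{\nu_i(c_i)}.$$

Algorithms are given approximations to the weights of any required constant precision.

**Theorem 5 (soft decoding).** Fix a sufficiently large prime p. Put q=p² and τ=⌊p/ln³p⌋. Let n=(p−1)p^m with m sufficiently large, and let 0≤k<n. One can construct, in deterministic polynomial time, an F_p-linear code 𝒞⊂F_q^n with minimum distance at least n−k and |𝒞|≥q^k2^{−n}. Given any weight system, a deterministic polynomial-time algorithm outputs O_p(1) codewords, including every c∈𝒞 with

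$$\operatorname{cost}(c)\le(n-k)\ln\tau-8n.\tag{1}$$

The information-theoretic limit has ln q in place of ln τ. Since ln τ/ln q→1/2, the decoder attains half of that limit. Half is exactly what unique decoding requires.

### Sources of the method

We use the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ], including their idea of weighting derivatives by order. It was extended to list recovery in [Je], and to polynomially large input lists over large prime fields in [B, Appendix C]. Choosing multiplicities from soft information goes back to Koetter and Vardy [KV]. The plan of decoding a Thommesen-type code is from [GI].

There are three new steps:

1. A count using integer partitions gives condition (1) with derivatives of order only O(τ log τ). This is small enough to work on curves over a fixed field.
2. An explicit subcode lets us solve the resulting nonlinear differential equation in fixed characteristic.
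3. At one particular inner rate, (1) matches half the GV distance.

## 2. Interpolation

Let K/F_q be a function field of genus g≤n with distinct rational places P_∞,P_1,…,P_n. Let A_k=L(kP_∞) and A=⋃_k A_k. Then dim A_k≥k+1−g. A nonzero element of A_k has at most k zeros, counted with degree and multiplicity.

Let ∂ be an F_q-derivation of K with the following two properties:

- ∂A_j⊂A_{j+β} for all j≥0.
- In a local parameter T at each P_i, we have ∂=u(T)·d/dT for some u∈F_q[[T]].

For Q∈K[Y_0,…,Y_d], write Q[f]=Q(f,∂f,…,∂^d f).

**Lemma 6.** Let τ≥2 be an integer and d=⌈τ ln(4τ)⌉. Suppose that βd²≤τn and k≤n. For every weight system there is a nonzero Q∈K[Y_0,…,Y_d], of total degree less than d+τ and with coefficients in A_{2τn+g}, such that Q[f]=0 for every f∈A_k whose evaluation vector (f(P_i))_i satisfies (1).

Given a basis of A_{2τn+g} and the local expansions, Q can be found in time 2^{O(d)}poly(n,q).

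*Proof.* **Partitions.** Put z=e^{−1/τ} and Z=Σ_λ z^{|λ|}. The sum is over all integer partitions, including the empty one, and it converges. Call λ *small* if it has at most d parts, each at most d.

The partitions containing a part j contribute z^jZ to the sum. So those with a part larger than d contribute at most

$$Z\sum_{j>d}z^j\le Z\tau z^d\le Z/4.$$

By conjugation, the same holds for those with more than d parts. Small partitions therefore contribute at least Z/2.

Let Π(w) count the partitions with |λ|≤w, and let Π₀(w) count the small ones among them. For every l≥0,

$$(1-z)\sum_{w\ge0}z^w\Pi_0(w)\ge Z/2,\qquad(1-z)\sum_{w\ge0}z^w\Pi(w+l)\le e^{l/\tau}Z.\tag{2}$$

**Unknowns.** For a parameter w≥0, consider

$$Q=\sum_{0\le c<\tau}\ \sum_{\lambda\text{ small},\,|\lambda|\le w}a_{c,\lambda}\,Y_0^c\prod_jY_{\lambda_j},\qquad a_{c,\lambda}\in A_{2\tau n+g}.$$

These polynomials form an F_q-space of dimension U(w)≥τ(2τn+1)Π₀(w).

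**Constraints.** For each i and each a∈F_q, choose an integer μ_{i,a}≥0 with

$$\tau\ln(1+\tau\nu_i(a))-2<\mu_{i,a}\le\tau\ln(1+\tau\nu_i(a)).$$

At P_i, form the series F=a+ξ_1T+ξ_2T²+⋯, where the ξ_j are indeterminates. Require that

$$Q[F]\equiv0\pmod{T^{\mu_{i,a}}}\quad\text{identically in the }\xi_j.\tag{3}$$

To count these linear conditions, give ξ_j weight j. Say that a series has *excess* at most s if, for every l, its T^l coefficient is a polynomial of weight at most l+s.

Both F and the elements of F_q[[T]] have excess at most 0. Excess bounds add under multiplication, and ∂ raises excess by at most 1. Hence Q[F] has excess at most w. Monomials in the ξ_j correspond to partitions, so the T^l coefficient of Q[F] lies in a fixed space of dimension Π(w+l). The number of conditions is thus at most

$$V(w)=\sum_{i,a}\ \sum_{0\le l<\mu_{i,a}}\Pi(w+l).$$

By (2),

$$(1-z)\sum_wz^wV(w)\le Z\tau\sum_{i,a}\big(e^{\mu_{i,a}/\tau}-1\big)\le Z\tau^2n<(1-z)\sum_wz^wU(w).$$

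So U(w)>V(w) for some w, and (3) has a nonzero solution.

The algorithm need not know w, since it can allow all small partitions. There are at most 4^d of them. Also μ_{i,a}≤d, so (3) involves only polynomials of degree at most 2d in ξ_1,…,ξ_{2d}. This gives the running time.

**Vanishing.** Let f∈A_k. Since d+τ≤τ ln τ+3τ, the pole order of Q[f] is at most

$$2\tau n+g+(d+\tau)k+\beta d^2\le k\tau\ln\tau+6\tau n+n.$$

By (3), Q[f] vanishes at P_i to order at least μ_{i,f(P_i)}. If (1) holds, then

$$\sum_i\mu_{i,f(P_i)}>\tau\sum_i\ln\big(\tau\nu_i(f(P_i))\big)-2n\ge k\tau\ln\tau+8\tau n-2n.$$

This exceeds the pole order, so Q[f]=0. ∎

## 3. Proof of Theorem 5

### 3.1 The curve

We use the Garcia–Stichtenoth function field K=F_q(x_1,…,x_m), where q=p² and

$$x_{i+1}^p+x_{i+1}=\frac{x_i^p}{x_i^{p-1}+1}.$$

Write x=x_1. The following facts are from [GS]; see also [St, §7.4].

- The extension K/F_q(x) is separable of degree p^{m−1}, and g≤p^m.
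- The pole of x is totally ramified. Call the place above it P_∞.
- All other ramification lies above the roots of x^p+x. A place with ramification index e_P has different exponent 2(e_P−1).
- The p²−p places x=a with a∈F_q and a^p+a≠0 split completely. This gives n=(p−1)p^m rational places P_1,…,P_n.

A basis of A_j, given by expressions in the x_i, can be computed in deterministic time poly(n,j) [SAKSD].

Call a place *ordinary* if it is neither a zero nor a pole of x^p+x. At an ordinary place E, expansions in T=x−x(E) over the residue field can be computed by Hensel lifting in the defining equations.

Set

$$\partial=(x^p+x)^2\,\frac{d}{dx}.$$

At a zero P of x^p+x, the differential dx vanishes to order 2e_P−2, while (x^p+x)² vanishes to order 2e_P. At an ordinary place, ∂ is a unit times d/dT. Hence ∂A⊂A.

At P_∞, the differential dx has valuation −2 and (x^p+x)² has valuation −2p^m. So we may take β=2p^m=2n/(p−1).

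For τ=⌊p/ln³p⌋ we have d=O(p/ln²p). Thus, for large p,

$$d+\tau<p,\qquad\beta d^2=O(np/\ln^4p)\le\tau n.$$

Lemma 6 therefore applies, and gives a polynomial Q of degree less than p.

The equation Q[f]=0 can have exponentially many solutions, because ∂ kills all p-th powers. We next construct a subspace of A_k that contains only boundedly many solutions of any such equation.

### 3.2 Any d+1 derivatives satisfy a relation

**Lemma 7.** There is Δ=Δ(p) with the following property. Let Q∈A[Y_0,…,Y_d] be nonzero of degree less than p, and let I⊂{0,…,p−1} have size d+1. There is a nonzero W_I∈A[Y_i : i∈I] of degree at most Δ such that

$$Q[f]=0\ \Longrightarrow\ W_I\big((\partial^if)_{i\in I}\big)=0.$$

It can be computed from Q with O_p(1) ring operations, applications of ∂ and zero tests.

*Proof.* Starting from Q, repeatedly take the partial derivative with respect to the highest-indexed variable present. All degrees are below p, so this reaches a nonzero element of A in fewer than p steps. For each solution f, the sequence therefore has consecutive members H,S with H[f]=0 and S[f]≠0. It suffices to treat each such pair and multiply the resulting polynomials.

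Let Y_j be the highest variable of H. Differentiating H[f]=0 expresses S[f]·∂^{j+1}f as a polynomial in f,…,∂^jf. Further differentiation and substitution give an integer a and polynomials G_0,…,G_{p−1}∈A[Y_0,…,Y_j], independent of f, such that

$$\partial^if=G_i[f]/S[f]^a\qquad(0\le i<p).$$

The integer a and the degrees of the G_i and of S^a are at most some c=c(p).

For W of degree at most b in the variables indexed by I, consider the K-linear map

$$W\longmapsto S^{ab}\,W\big((G_i/S^a)_{i\in I}\big)\bmod H.$$

Its domain has dimension at least b^{d+1}/(d+1)!. Its image is represented by polynomials of degree at most cb in j+1≤d+1 variables, taken modulo H. That space has dimension at most p(cb+1)^d.

For a sufficiently large b=b(p), the kernel is nonzero. Every kernel element vanishes on the solutions under consideration. Cramer's rule, applied to a linear system of bounded size, gives such an element with coefficients in A. ∎

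### 3.3 An evasive subspace

The next construction adapts the evasive sets of Dvir, Kollár and Lovett [DKL]. Taking the exponents to be powers of p makes the set F_p-linear.

Let B be the least power of p greater than Δ. For a finite field 𝔽 of characteristic p, define

$$\mathcal U=\Big\{y\in\mathbb F^p:\ \sum_{i=0}^{p-1}i^{\,j}\,y_i^{B^i}=0\ \text{ for }0\le j<d\Big\},$$

where 0⁰=1. This is an F_p-subspace of index at most |𝔽|^d.

**Lemma 8.** For each I⊂{0,…,p−1} of size d+1, let W_I∈𝔽[Y_i : i∈I] be nonzero of degree at most Δ. Then the W_I have at most ℓ=B^{p²} common zeros in 𝒰.

*Proof.* All the equations have degree at most B^p, and there are p variables. By Bézout's inequality, it suffices to show that they have finitely many solutions over the algebraic closure.

Suppose instead that the solution set contains an irreducible curve. Choose a place of its function field, with valuation v, at which some coordinate has a pole. Put

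$$\omega=\max_i\big(-B^iv(y_i)\big)>0,$$

and let J be the set of indices attaining the maximum.

The leading coefficients in the equations of 𝒰 give a nontrivial linear dependence among the Vandermonde columns (i^j)_{0≤j<d} with i∈J. Hence |J|≥d+1. Choose I⊂J of size d+1.

A monomial ∏_{i∈I}y_i^{a_i} of W_I has valuation −ωΣ_i a_iB^{−i}. Since every a_i<B, distinct monomials have distinct valuations. So W_I does not vanish on the curve, a contradiction. ∎

### 3.4 The code and its decoder

We need one known fact about folded Reed–Solomon codes.

**Fact ([GW, KRSW]).** For every ℓ and γ>0 there are s₀ and L such that the following holds. If s≥s₀ and 𝔽₀ is a finite field with |𝔽₀|>sn′, there is an explicit 𝔽₀-linear code 𝒟⊂(𝔽₀^s)^{n′} of rate at least 1−γ. Every product of n′ sets of size at most ℓ contains at most L of its codewords. For fixed ℓ, γ and s, these can be found in deterministic time |𝔽₀|^{O(1)}.

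Take ℓ from Lemma 8, noting that it does not depend on 𝔽, and take γ=1/p. Put

$$t_0=\lceil4\log_qn\rceil,\quad t=s_0t_0,\quad\mathbb F_0=\mathbb F_{q^{t_0}},\quad\mathbb F=\mathbb F_{q^t},\quad n'=\lfloor k/(pt)\rfloor+1.$$

For large n we have k<ptn′≤2n. Identify 𝔽^p with 𝔽₀^{ps₀}, and let 𝒟⊂(𝔽^p)^{n′} be the code given by the Fact.

The number of places of degree t is at least (q^t−(2+7g)q^{t/2})/t [St, Corollary 5.2.10]. At most p^m+1 places are not ordinary. So there are distinct ordinary places E_1,…,E_{n′} of degree t. Since |𝔽| is polynomial in n, we can find them by enumerating solutions of the tower equations over 𝔽, one coordinate at a time.

Define the linear map

$$\mathcal J:A_k\to(\mathbb F^p)^{n'},\qquad\mathcal J(f)_j=\big((\partial^if)(E_j)\big)_{0\le i<p}.$$

If f vanishes at E_j to order exactly i<p, then (∂^if)(E_j)≠0. Thus 𝒥(f)=0 forces at least ptn′>k zeros, and 𝒥 is injective.

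Let 𝒞 be the set of evaluation vectors (f(P_1),…,f(P_n)) of those f∈A_k for which

$$\mathcal J(f)\in\mathcal D\cap\mathcal U^{n'}.$$

This code is F_p-linear and can be computed by linear algebra. Its distance is at least n−k. For large p,

$$\log_q|\mathcal C|\ge k-g-\frac{d+1}{p}\,ptn'\ge k-O(n/\ln^2p)\ge k-\frac n{\log_2q}.$$

The decoder has four steps.

1. Compute Q by Lemma 6, and all the W_I by Lemma 7. Every function that occurs lies in A_{O_p(n)}, so expansions with O_p(n) terms suffice for exact computation.
2. For each E_j and each I, expand the coefficients of W_I at E_j. Divide by the largest power of T that divides all of them, and set T=0. This gives a nonzero polynomial over 𝔽 of degree at most Δ.
3. For each j, enumerate the common zeros of these polynomials in 𝒰. This takes polynomial time, because |𝔽|^p is polynomial in n. By Lemma 8 there are at most ℓ zeros.
4. Find the at most L codewords of 𝒟 in the product of these lists. For each one in the image of 𝒥, invert 𝒥 and output the evaluation vector.

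Suppose that f gives a codeword satisfying (1). Then Q[f]=0, so every W_I vanishes on the derivatives of f. These derivatives are regular at E_j, so the relations survive the reduction in step 2. Hence 𝒥(f)_j lies in the j-th list for every j, and step 4 finds f. This proves Theorem 5. ∎

## 4. Binary codes

Put θ=δ/(1−δ)<1 and α=ln(2−2δ)>0. Direct calculation gives

$$\alpha-\delta\ln(1/\theta)=(1-h(\delta))\ln2.\tag{4}$$

Take p, q, τ and n as in Theorem 5, and set

$$b=\lceil(\ln q)/\alpha\rceil,\qquad N=nb,\qquad\Gamma=b+2.$$

Below, dist denotes unnormalized Hamming distance.

**Lemma 9.** There is an injection φ:F_q→{0,1}^b such that, for every y∈{0,1}^b,

$$\sum_{a\in\mathbb F_q}\theta^{\operatorname{dist}(\varphi(a),y)}\le\Gamma.$$

*Proof.* Injections exist because q≤e^{αb}≤2^b. Fix y. For uniform x∈{0,1}^b, the variable X=θ^{dist(x,y)} lies in [0,1] and has mean e^{−αb}≤1/q. Hence 𝔼e^X≤1+(e−1)/q. The sum S of q independent copies therefore satisfies 𝔼e^S≤e^{e−1}.

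Sampling without replacement does not increase the expectation of a convex function of the sum [Ho, Theorem 4]. So a uniformly random injection fails at y with probability at most e^{e−1−Γ}<2^{−b}. A union bound over y finishes the proof. ∎

Since b is constant, we can find φ by exhaustive search. Apply Theorem 5 with k=n−r, where

$$r=\left\lceil\frac{\tfrac12\delta N\ln(1/\theta)+n(\ln\Gamma+8)}{\ln\tau}\right\rceil.\tag{5}$$

As p→∞, we have (ln q)/b→α, (ln q)/(ln τ)→2 and (ln Γ)/b→0. By (4), it follows that r<n for large p, and that

$$\frac{\ln|\mathcal C|}{N}\ge\frac{(n-r)\ln q-n}{N}=(1-h(\delta))\ln2-o_{p\to\infty}(1).$$

Fix p large enough that |𝒞|≥2^{(1−h(δ)−ε/2)N} and b≥4/ε.

Given v_i∈F_q^* and w_i∈F_q, define

$$\varphi_i(a)=\varphi(v_ia+w_i),\qquad\Phi(c)=(\varphi_1(c_1),\dots,\varphi_n(c_n))\in\{0,1\}^N.$$

The map Φ is injective.

### Proof of Theorem 2

Split the received word y into blocks y_1,…,y_n of length b, and put

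$$\nu_i(a)=\theta^{\operatorname{dist}(\varphi_i(a),y_i)}/\Gamma.$$

This is a weight system by Lemma 9. If dist(Φ(c),y)≤δN/2, then (5) gives

$$\operatorname{cost}(c)\le\tfrac12\delta N\ln(1/\theta)+n\ln\Gamma\le r\ln\tau-8n.$$

So Theorem 5 list decodes Φ(𝒞) from δN/2 errors, for every choice of the v_i and w_i. Taking v_i=1 and w_i=0 gives a deterministic construction. ∎

### Proof of Theorem 1

Choose the v_i and w_i independently and uniformly. Call c∈𝒞 *bad* if dist(Φ(c),Φ(c′))≤δN for some other c′∈𝒞.

**Few codewords are bad.** If c_i≠c′_i, then (v_ic_i+w_i, v_ic′_i+w_i) is a uniformly random pair of distinct field elements. Lemma 9 gives

$$\mathbb E\,\theta^{\operatorname{dist}(\varphi_i(c_i),\varphi_i(c_i'))}\le\frac{\Gamma}{q-1}\le\frac{2\Gamma}{q}.$$

If c and c′ differ in j positions, then independence and Markov's inequality give

$$\Pr\big[\operatorname{dist}(\Phi(c),\Phi(c'))\le\delta N\big]\le\theta^{-\delta N}(2\Gamma/q)^j.$$

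The code 𝒞 has distance at least r. By the Singleton bound, at most q^{j−r+1} codewords differ from c on exactly a given set of j≥r positions. Summing over the at most 2^n sets gives

$$\Pr[c\text{ is bad}]\le(4\Gamma)^n\,q^{1-r}\,\theta^{-\delta N}.$$

Since q≥τ², equation (5) implies q^r≥θ^{−δN}Γ^{2n}e^{16n}. So this probability is at most 4^{−n} for large n. By Markov's inequality, with probability at least 1−2^{−n}, at most a 2^{−n} fraction of 𝒞 is bad.

Fix such an outcome, and let

$$C=\{\Phi(c):c\in\mathcal C\text{ is not bad}\}.$$

Property 1 holds by definition.

**Encoding.** Let u=⌈n/log₂p⌉. Using an F_p-basis, identify 𝒞 with M×F_p^u. The set M is the message set, and |M|≥2^{(1−h(δ)−ε)N} because b≥4/ε. Give M the structure of a finite field. Enlarging p at the outset if necessary, we have |M|≥2^n. Fix efficiently invertible injections of {0,1}^n into M and into F_p^u.

As the last part of the construction, choose a uniformly random polynomial G over M of degree less than N. For m∈M and ω∈{0,1}^n, define

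$$\operatorname{Enc}(m,\omega)=\Phi\big(m+G(\omega),\,\omega\big).$$

Fix m. Over the choice of G, the events Enc(m,ω)∉C are N-wise independent. Their probabilities sum to at most

$$\frac{\#\{\text{bad codewords}\}}{|M|}\le2^{-n}p^u\le p.$$

So the probability that at least N of them occur is at most p^N/N!. Take a union bound over the at most 2^N messages. Except with probability (2p)^N/N!, every message has fewer than N failing strings ω. Since n=N/b, this proves property 2.

**Decoding.** Suppose that Φ(c)∈C and dist(Φ(c),y)≤δN/2. Run the list decoder from the proof of Theorem 2, and discard all words farther than δN/2 from y. The word Φ(c) remains. Any other remaining word would lie within δN of Φ(c), which is impossible because c is not bad. From c=(m+G(ω),ω) we read off ω, and then m. This proves property 3. ∎

## 5. Proof of Theorem 3

We use Kopparty's solver for differential equations.

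**Fact ([Ko, Theorem 4.3], as restated in [BCPZZ]).** Let p be prime and d≤k<p. Let Q∈F_p[X,Y_0,…,Y_d] be nonzero, with degree less than p in each Y_j. Suppose that its weighted degree is less than p² when X has weight 1 and Y_j has weight k−j. Then all f of degree at most k with Q(X,f,f′,…,f^{(d)})=0 can be found in time p^{O(d+1)}.

The original statement uses Hasse derivatives. These differ from ordinary derivatives by the nonzero factors j!.

Now let p grow. Apply Lemma 6 to K=F_p(X), with all n=p points of F_p, with ∂=d/dX and g=β=0, and with τ=⌊p^{1−ε/4}⌋. Let φ be binary expansion on b=⌈log₂p⌉ bits. Put N=pb and

$$k=p-\left\lceil\frac{Nh(\delta)\ln2+8p}{\ln\tau}\right\rceil.$$

Encode each polynomial f of degree at most k as (φ(f(a)))_{a∈F_p}. The rate is

$$1-\frac{h(\delta)}{1-\varepsilon/4}-o(1)\ge1-h(\delta)-\frac\varepsilon3-o(1).$$

Given y, put ν_i(a)=δ^j(1−δ)^{b−j}, where j=dist(φ(a),y_i). This is a weight system because φ is injective. Every codeword within distance δN of y has cost at most Nh(δ)ln 2, so it satisfies (1).

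The polynomial Q from Lemma 6 has degree O(d) in the Y_j and weighted degree O(dp), where d=O(p^{1−ε/4}ln p). So the Fact applies. For large p, the total time, and hence also the list size, is

$$p^{O(d)}\le\exp(N^{1-\varepsilon/5}).$$

To reduce the list size, write the coefficient vector of f as (m,m′), where m′ consists of ⌈εN/(3log₂p)⌉ coordinates. Keep only the vectors with m′=G(m). Here G is drawn from a standard, efficiently computable family of t-wise independent uniform functions, with t=⌈4/ε⌉. The rate remains at least 1−h(δ)−ε.

Any t distinct codewords all survive with probability at most 2^{−tεN/3}. Each ball of radius δN originally contains 2^{o(N)} codewords. So the probability that some ball retains t codewords is at most

$$2^{N+o(N)-t\varepsilon N/3}=2^{-\Omega(N)}.\qquad∎$$

## 6. Proof of Theorem 4

We first need a sublattice of small index that corrects sparse integer errors. The construction is a multilevel one, in the style of Construction D.

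**Lemma 10.** For all κ,γ>0 there is η>0 such that the following holds for large N. One can construct, in polynomial time, a sublattice S⊂ℤ^N of index at most e^{γN}. Every z∈ℤ^N with ‖z‖²≤κN and at most ηN nonzero entries can be recovered in polynomial time from any representative of z+S. In particular, no nonzero such z lies in S.

*Proof.* For each small σ>0, we first build a parity-check matrix over F_3, with O(σ^{1/3}N) rows, that efficiently corrects σN errors.

Cut the coordinates into blocks of length l=⌈log₃N⌉. In each block use a greedy linear code correcting ⌊l√σ⌋ errors, decoded by exhaustive search. This needs O(σ^{1/3}l) checks per block, and none if l√σ<1. At most ⌊N√σ/l⌋ blocks are decoded incorrectly. Viewing blocks as elements of F_{3^l}, twice that many Reed–Solomon checks repair them.

Now write z=Σ_j3^jz_j with z_j∈{−1,0,1}^N. Wherever z_j is nonzero, the entry of z has absolute value at least 3^j/2. So z_j has weight at most σ_jN, where σ_j=min(η,4κ·9^{−j}).

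For each j with σ_jN≥1, let H_j be an integer lift of the matrix for σ_j. Let S be defined by the congruences H_jx≡0 mod 3^{j+1}. Once z_0,…,z_{j−1} are known, the value of H_jz mod 3^{j+1} determines H_jz_j mod 3, and hence z_j.

The logarithm of the index is O(N)·Σ_j(j+1)σ_j^{1/3}. This sum tends to 0 as η→0. ∎

**Construction.** Fix a large b≥200. By Siegel's mean value theorem [Si], the sum Σ_{x≠0}e^{−π‖x‖²} has mean 1 over lattices of determinant 1 in ℝ^b. By continuity, there is a rational lattice Λ₀ of determinant 1 with Σ_{x∈Λ₀}e^{−π‖x‖²}≤3. Poisson summation then gives

$$\sum_{x\in\Lambda_0}e^{-\pi\|x-y\|^2}\le3\qquad\text{for all }y\in\mathbb R^b.\tag{6}$$

Fix a basis of Λ₀. Choose κ so that the squared length of each coordinate vector is at most κ times the squared Euclidean length. Take η from Lemma 10 with γ=1/b.

For a large prime p, define a homomorphism ψ:Λ₀→F_p⊂F_q in coordinates by

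$$\psi(a_0,\dots,a_{b-1})=\sum_ja_j\lfloor p^{1/b}\rfloor^j\bmod p.$$

Every nonzero kernel vector has a coordinate of absolute value at least ⌊p^{1/b}⌋. Fix p so large that all these vectors have squared length at least b/η.

Put N=nb, and take 𝒞 from Theorem 5 with n−k=⌈N/(2ln q)⌉+1. View S as a sublattice of Λ₀^n. Choose independent uniform v_i∈F_q^*, and set

$$\Lambda=\{x\in S:(v_i\psi(x_i))_{i\le n}\in\mathcal C\},\qquad\pi D^2=N/2-3n.$$

A basis of Λ can be computed by integer linear algebra. Its determinant satisfies

$$\det\Lambda\le e^n\,q^n/|\mathcal C|\le q^2e^{N/2+2n}.$$

Hence D/(det Λ)^{1/N}≥(1−O(1/b))√(N/(2πe)), which is the required bound when b is large.

**Minimum distance.** Consider x∈Λ₀^n with 0<‖x‖≤D. If ψ(x_i)=0 for all i, then x has at most ηN/b nonzero blocks, because D²≤N. Lemma 10 shows that x∉S.

Otherwise, the vector (v_iψ(x_i))_i is uniform among the (q−1)^j vectors with a given support of some size j≥1. By the Singleton bound, it lies in 𝒞 with probability at most

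$$q^{j-(n-k)+1}/(q-1)^j\le2^ne^{-N/2}.$$

By (6), there are at most 3^ne^{πD²} choices of x. The total failure probability is therefore at most (6/e³)^n.

**Decoding.** Given y, let x_i(a) be a closest point to y_i in the set {u∈Λ₀ : v_iψ(u)=a}. This is a closest vector problem in constant dimension. Put

$$\nu_i(a)=\tfrac13e^{-\pi\|x_i(a)-y_i\|^2},$$

with ν_i(a)=0 if the set is empty. By (6), this is a weight system.

Suppose that x∈Λ and ‖x−y‖≤D/2. Since b≥200 and p is large, the codeword c=(v_iψ(x_i))_i satisfies

$$\operatorname{cost}(c)\le N/8+n\ln3\le N/5-8n\le(n-k)\ln\tau-8n.$$

So c appears in the list produced by Theorem 5.

For this c, put x′=(x_i(c_i))_i. Then ‖x′−x‖≤D, and every block of x′−x lies in ker ψ. As above, x′−x satisfies the hypotheses of Lemma 10. Since x′−x≡x′ mod S, we recover x′−x, and hence x. The decoder does this for every listed codeword and returns the closest lattice vector found. By the distance bound, that vector is x. ∎

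## 7. What remains open

Polynomial-time binary list decoding at full capacity remains open. Lemma 6 effectively requires τ to be at most about n/g. Over a fixed field, the Drinfeld–Vlăduţ bound limits n/g asymptotically to √q−1. So a better family of curves cannot improve the factor 1/2 in this argument.

Our binary codes are not linear, because Lemma 7 needs large characteristic. Theorem 1 also does not give a deterministic construction of codes on the GV bound.

## References

- [A] *Concatenated codes with one inner code: low-rate Gilbert–Varshamov asymptotics from algebraic-geometric codes.* arXiv:2611.16179.
- [B] *Exponential quantum advantages for decoded quantum interferometry in the streaming setting.* arXiv:2610.01902.
- [BCPZZ] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. *Algorithmic list decoding of Reed–Solomon codes up to capacity.* arXiv:2609.08005.
- [DKL] Z. Dvir, J. Kollár, S. Lovett. *Variety evasive sets.* Comput. Complexity, 2014.
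- [DMW] D. Doron, J. Mosheiff, M. Wootters. *When do low-rate concatenated codes approach the Gilbert–Varshamov bound?* RANDOM 2024.
- [GI] V. Guruswami, P. Indyk. *Efficiently decodable codes meeting Gilbert–Varshamov bound for low rates.* SODA 2004.
- [GR08] V. Guruswami, A. Rudra. *Explicit codes achieving list decoding capacity.* IEEE Trans. Inf. Theory, 2008.
- [GR09] V. Guruswami, A. Rudra. *Better binary list decodable codes via multilevel concatenation.* IEEE Trans. Inf. Theory, 2009.
- [GS] A. Garcia, H. Stichtenoth. *On the asymptotic behaviour of some towers of function fields over finite fields.* J. Number Theory, 1996.
- [GW] V. Guruswami, C. Wang. *Linear-algebraic list decoding for variants of Reed–Solomon codes.* IEEE Trans. Inf. Theory, 2013.
- [Ho] W. Hoeffding. *Probability inequalities for sums of bounded random variables.* JASA, 1963.
- [Je] F. G. Jeronimo. *Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes.* arXiv:2609.05870.
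- [KM] E. Kirshanova, E. Malygina. *Construction-D lattice from Garcia–Stichtenoth tower code.* Des. Codes Cryptogr., 2024.
- [Ko] S. Kopparty. *List-decoding multiplicity codes.* Theory of Computing, 2015.
- [KRSW] S. Kopparty, N. Ron-Zewi, S. Saraf, M. Wootters. *Improved decoding of folded Reed–Solomon and multiplicity codes.* arXiv:1805.01498.
- [KV] R. Koetter, A. Vardy. *Algebraic soft-decision decoding of Reed–Solomon codes.* IEEE Trans. Inf. Theory, 2003.
- [MP] E. Mook, C. Peikert. *Lattice (list) decoding near Minkowski's inequality.* arXiv:2010.04809.
- [MRRSW] J. Mosheiff, N. Resch, N. Ron-Zewi, S. Silas, M. Wootters. *LDPC codes achieve list decoding capacity.* FOCS 2020.
- [Ru] A. Rudra. *List decoding and property testing of error-correcting codes.* PhD thesis, University of Washington, 2007.
- [SAKSD] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. *A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound.* IEEE Trans. Inf. Theory, 2001.
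- [Si] C. L. Siegel. *A mean value theorem in geometry of numbers.* Ann. of Math., 1945.
- [ST] S. Srivastava, M. Tulsiani. *List decoding expander-based codes up to capacity in near-linear time.* arXiv:2504.20333.
- [St] H. Stichtenoth. *Algebraic Function Fields and Codes*, 2nd ed. Springer, 2009.
- [Th] C. Thommesen. *The existence of binary linear concatenated codes with Reed–Solomon outer codes which asymptotically meet the Gilbert–Varshamov bound.* IEEE Trans. Inf. Theory, 1983.
- [TV] M. Tsfasman, S. Vlăduţ. *Algebraic-Geometric Codes.* Kluwer, 1991.
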